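\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbf C}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\Zt}{\mathbf Z_{(2)}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\KK}{\mathbb K}
\newcommand{\et}{\mathrm{et}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\SO}{SO}

\title[Odd isogenies and the diagonal of cubic fourfolds]
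{Odd isogenies and decomposition of the diagonal of cubic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the existence of an integral decomposition of the diagonal of a
smooth complex cubic fourfold \(X\) depends only on the polarized Hodge
structure \(T(X)\otimes\Zt\), where \(T(X)\) is the transcendental lattice.
We also show that such a decomposition exists if and only if the
\(K\)-motive of the Kuznetsov component of \(X\) is a direct summand of the
\(K\)-motive of a surface. The first result uses Markman's twisted vector
bundles and a parity calculation in the \(K\)-theory of the variety of lines.
The second holds for every fourfold with \(\CH_0=\ZZ\) whose cohomology is
torsion free and concentrated in even degrees.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A smooth cubic fourfold \(X\) carries two structures of K3 type: the Hodge
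structure on its transcendental lattice \(T(X)\), studied by Hassett
\cite{Has}, and the Kuznetsov component \(\Ku(X)\) of its derived category
\cite{Kuz}. It was long expected that \(X\) is rational exactly when they
come from a K3 surface; see also \cite{AT}. Following the proof by
Katzarkov, Kontsevich, Pantev, and Yu \cite{KKPY} that the very general
cubic fourfold is irrational, Gu\'er\'e \cite{Gu} showed that the
Hodge-theoretic condition is necessary. Singh \cite{Si} proved that it is
sufficient when \(X\) contains a plane. According to the preprint
\cite{OAI}, it is not sufficient in general.

Much less is known about stable rationality. A smooth projective variety
\(V\) of dimension \(n\) has a \emph{decomposition of the diagonal} if
\begin{equation}\label{eq:dec}
 \Delta_V=V\times x+\Gamma\quad\text{in }\CH^n(V\times V),
\end{equation}
where \(x\) is a point and \(\Gamma\) is supported on \(D\times V\) for a
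proper closed subset \(D\subset V\). The coefficients are integral. This is
equivalent to the universal triviality of \(\CH_0(V)\), and it holds if
\(V\) is stably rational or retract rational. It fails for very general
hypersurfaces of degree at least four, by \cite{BBPZ} and the earlier work
cited there, and for very general cubic threefolds \cite{EGS}. No smooth
complex cubic fourfold is known for which it fails. Cubic fourfolds
containing a plane form one of the two cases left open in Schreieder's work
on quadric surface bundles over \(\PP^2\) \cite{Sch}; their zero-cycles and
unramified cohomology were studied by Auel, Colliot-Th\'el\`ene, and
Parimala \cite{ACP}.

Voisin \cite{V2} proved that a cubic threefold satisfies \eqref{eq:dec} if
and only if the minimal curve class of its intermediate Jacobian is
algebraic. Thus, in dimension three, the property is determined by Hodge
theory and is preserved by suitable isogenies of odd degree. In dimension
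four, she proved \eqref{eq:dec} on the Hassett divisors \(\cC_d\) with
\(4\nmid d\). Shen \cite{Sh} gave a criterion in terms of surfaces in the
square of the variety of lines. It is not apparent from that criterion that
either K3 structure determines the answer. The known comparison of the
motives of Fourier--Mukai partners \cite{FV} has rational coefficients,
whereas the obstruction to \eqref{eq:dec} is two-torsion.

The present paper shows that each of the two structures determines whether
\eqref{eq:dec} holds. Let \(\Zt\) be the ring of rational numbers with odd
denominator. An \emph{odd isogeny} between cubic fourfolds \(X\) and \(X'\)
is a Hodge isometry
\[
 T(X)\otimes\Zt\simeq T(X')\otimes\Zt .
\]
We write \(U(-)\) for the integral \(K\)-motive, also called the
noncommutative motive; see \S\ref{subsec:K}. Surfaces are smooth and
projective, but need not be connected.

The main result is the following.

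\begin{theorem}\label{thm:main}
Let \(X\subset\PP^5\) be a smooth complex cubic fourfold.
\begin{enumerate}
\item[(a)] Let \(X'\) be a smooth cubic fourfold related to \(X\) by an odd
isogeny. Then \(X\) has a decomposition of the diagonal if and only if
\(X'\) has one.
\item[(b)] The fourfold \(X\) has a decomposition of the diagonal if and
only if \(U(\Ku(X))\) is a direct summand of \(U(Z)\) for some surface
\(Z\).
\end{enumerate}
\end{theorem}

Part (b) has the shape of Kuznetsov's conjecture, with rationality and
derived equivalence replaced by their motivic counterparts. In this form
the statement is true for every smooth cubic fourfold. It is a special case
of a result on fourfolds satisfying
\begin{equation}\label{eq:hyp}
 \CH_0(X)=\ZZ,\qquad H^*(X,\ZZ)\text{ is torsion free},\qquad
 H^{\mathrm{odd}}(X,\ZZ)=0 .
\end{equation}

\begin{theorem}\label{thm:general}
A smooth projective complex fourfold \(X\) satisfying \eqref{eq:hyp} has a
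decomposition of the diagonal if and only if \(U(X)\) is a direct summand of
\(U(Z)\) for some surface \(Z\).
\end{theorem}

For earlier comparisons between Chow motives and \(K\)-motives, see
\cite{GO,BT}. The closest integral result is Gorchinskiy's theorem on
threefolds whose \(K\)-motive is of unit type \cite{Go}.

\medskip
\noindent\textbf{Outline of Proof.}
By an argument of Voisin and Shen, a decomposition of the diagonal makes the
identity of the reduced Chow motive of \(X\) factor through a surface. Under
\eqref{eq:hyp}, a \(K\)-theory class on \(X\times Z\) is, up to external
products, the class of a cycle of codimension three. Hence correspondences
with surfaces can be transported in \(K\)-theory without introducing
denominators. For Theorem~\ref{thm:general}, it remains to show that cycles
of codimension four on \(X\times X\) inject into graded \(K\)-theory. We
deduce this from the Beilinson--Lichtenbaum theorem.

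For Theorem~\ref{thm:main}(a), we need a \(K\)-theory class on
\(X\times X'\) acting as a two-adic unit times the given isogeny. Markman's
twisted bundles \cite{Ma2} give an algebraic class that identifies the
topological \(K\)-groups of the varieties of lines after localization at
two. For a very general cubic, the primitive cohomology occurs three times
in that \(K\)-group. A Riemann--Roch calculation shows that the universal
line accounts for two of these three copies modulo two. Since \(2+2>3\),
some composite from \(X\) to \(X'\) has odd multiplier. Specialization then
treats all pairs.

\medskip
We obtain the following consequences.

\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item[(1)] Let each of \(X,X'\) be a smooth cubic, Gushel--Mukai, or Verra
fourfold. If their K3 categories are Fourier--Mukai equivalent, then \(X\)
has a decomposition of the diagonal if and only if \(X'\) has one.
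\item[(2)] Let \(d>6\) with \(d\equiv0,2\pmod6\), and let \(m\) be odd. The
very general member of \(\cC_d\) has a decomposition of the diagonal if and
only if the very general member of \(\cC_{dm^2}\) has one.
\item[(3)] Suppose that a cubic fourfold \(X\) has a decomposition of the
diagonal. Among the deformations of \(X\) along which all its Hodge classes
remain Hodge, those with a decomposition of the diagonal and no further
Hodge classes are dense in the analytic topology.
\end{enumerate}
\end{corollary}

We do not decide whether the very general cubic fourfold, or the very
general one containing a plane, has a decomposition of the diagonal. Their
stable rationality therefore remains open.

\medskip
\noindent\textbf{Outline.}
Section~2 collects the results that we use on lattices, \(K\)-motives,
cycles of small codimension, and hyperk\"ahler fourfolds. Sections~3.1
and~3.2 prove Theorem~\ref{thm:general}. Sections~3.3 and~3.4 realize odd
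isogenies in \(K\)-theory, first on the varieties of lines and then on the
cubics. Section~3.5 completes the proofs of Theorem~\ref{thm:main} and
Corollary~\ref{cor:main}.

\section{Preliminaries}

All varieties are complex. For an abelian group \(M\), put
\(M_{(2)}=M\otimes\Zt\).

\subsection{Cubic fourfolds and lattices}\label{subsec:cubic}
Let \(X\) be a smooth cubic fourfold with hyperplane class \(h\). Inside the
unimodular lattice \(H^4(X,\ZZ)\), write
\[
 A(X)=H^4(X,\ZZ)\cap H^{2,2}(X),\qquad T(X)=A(X)^\perp,\qquad
 L(X)=(h^2)^\perp .
\]
The lattice \(L(X)\) is even, of rank \(22\) and discriminant \(3\). Hence
\(L(X)_{(2)}\) is even and unimodular over \(\Zt\). We use two theorems on
quadratic forms over local rings \cite[\S4]{Kn}.
\begin{enumerate}
\item[(L1)] Every isometry between primitive submodules of \(L(X)_{(2)}\)
extends to an isometry of \(L(X)_{(2)}\).
\item[(L2)] The orthogonal group of \(L(X)_{(2)}\) is generated by the
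reflections
\[
 \rho_u(x)=x-\frac{2(x,u)}{(u,u)}\,u,
\]
where \(u\in L(X)\) is primitive and \((u,u)/2\) is odd.
\end{enumerate}

We also use the following facts about cycles on \(X\).
\begin{enumerate}
\item[(C1)] All integral Hodge classes on \(X\) are algebraic
\cite[Theorem~18]{V1}.
\item[(C2)] The cycle \(2\Delta_X-2(X\times x)\) is rationally equivalent to
a cycle supported on \(D\times X\) with \(D\ne X\). This holds because \(X\)
has a unirational parametrization of degree two.
\item[(C3)] If an equality of the form \eqref{eq:dec} holds in
\(H^8(X\times X,\ZZ)\), then \(X\) has a decomposition of the diagonal
\cite[Theorem~1.1]{V2}.
\end{enumerate}

\subsection{\texorpdfstring{\(K\)}{K}-motives}\label{subsec:K}
For a smooth projective variety \(V\), let \(K(V)\) be its Grothendieck
group. Classes in \(K(V\times W)\) compose as correspondences, with identity
\([\OO_\Delta]\). The idempotent completion of the resulting additive
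category is the category of \(K\)-motives, and \(U(V)\) is the object
defined by \(V\). An admissible subcategory \(\mathcal A\subset D^b(V)\)
defines a direct summand \(U(\mathcal A)\) of \(U(V)\). Semiorthogonal
decompositions give direct sums, and Fourier--Mukai equivalences give
isomorphisms; see \cite[\S4]{GO}. For a cubic fourfold,
\begin{equation}\label{eq:Ku}
 U(X)\simeq U(\Ku(X))\oplus U(\mathrm{pt})^{\oplus3},
 \qquad U(\mathrm{pt})^{\oplus3}\simeq U(\PP^2).
\end{equation}
A cycle or a \(K\)-theory class on \(V\times W\) is \emph{decomposable} if
it is an integral combination of external products. A composite of
correspondences is decomposable as soon as one factor is.

Let \(F^iK(V)\) be the filtration by codimension of support. There is a
surjective ring homomorphism
\[
 \varphi:\CH^*(V)\longrightarrow\gr^*_FK(V),
\]
compatible with pullback and proper pushforward. Its kernel in degree
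\(i\geq1\) is killed by \((i-1)!\); see
\cite[Examples~15.1.5 and~15.3.6]{Fu}. We say that \(a\in F^iK(V)\)
\emph{lifts} \(\alpha\in\CH^i(V)\) if its image in \(\gr^i_F\) is
\(\varphi(\alpha)\). In that case \(\ch(a)\) equals \([\alpha]\) plus terms
of higher degree.

A class \(a\in K(V\times W)\) acts on rational cohomology by
\[
 a_H(y)=\mathrm{pr}_{W*}\bigl(\ch(a)\cdot\mathrm{pr}_V^*(y\cdot\td V)\bigr).
\]
By Riemann--Roch, this is compatible with composition. Put
\[
 \KK(V)=\ch\bigl(K^0_{\mathrm{top}}(V)\bigr)_{(2)}
 \subset H^{\mathrm{even}}(V,\QQ).
\]
Then \(a_H\) maps \(\KK(V)\) into \(\KK(W)\). It is a \emph{Hodge map}, by
which we mean that it preserves the grading of complex cohomology by
\(p-q\).

For a cubic fourfold, \(L(X)_{(2)}\subset\KK(X)\) by
\cite[Proposition~2.3]{AT}. If \(y\in\KK(X)\) and \(z\in L(X)_{(2)}\), then
\(\int yz=\int yz\td X\) lies in \(\Zt\). Since \(L(X)_{(2)}\) is
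unimodular, taking the primitive component in degree four defines a Hodge
map
\begin{equation}\label{eq:proj}
 \pi:\KK(X)\longrightarrow L(X)_{(2)} .
\end{equation}

\subsection{Cycles of small codimension}\label{subsec:small}
Let \(W\) be a smooth connected projective variety. By the theorem of
Merkurjev and Suslin, Bloch's map
\[
 \lambda:\CH^2(W)_{\mathrm{tors}}\longrightarrow H^3(W,\QQ/\ZZ)
\]
is injective \cite{CSS}. It is compatible with correspondences, and its
analogue for divisors is the isomorphism
\(\Pic(W)_{\mathrm{tors}}\simeq H^1(W,\QQ/\ZZ)\).

Suppose that \(\CH_0(W)=\ZZ\). By Bloch and Srinivas
\cite[Theorem~1]{BS}, homologically trivial cycles of codimension two on
\(W\) are algebraically trivial, and their classes form the group of points
of an abelian variety. If \(X\) satisfies \eqref{eq:hyp}, that abelian
variety has no torsion points, by the injectivity of \(\lambda\). Hence
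\begin{equation}\label{eq:BS}
 \Pic(X)=H^2(X,\ZZ),\qquad \CH^2(X)\hookrightarrow H^4(X,\ZZ).
\end{equation}
The same hypothesis \(\CH_0(W)=\ZZ\) implies that the unramified cohomology
group \(H^4_{\mathrm{nr}}(W,\QQ/\ZZ)\) is killed by a positive integer
\cite[\S3]{CV}.

Finally, the Beilinson--Lichtenbaum theorem \cite{Voe} gives an isomorphism
and an exact sequence of motivic cohomology groups
\begin{equation}\label{eq:BL}
\begin{gathered}
 H^3(W,\ZZ(2))\simeq H^3_\et(W,\ZZ(2)),\\
 0\longrightarrow H^5(W,\ZZ(3))\longrightarrow H^5_\et(W,\ZZ(3))
 \longrightarrow H^4_{\mathrm{nr}}(W,\QQ/\ZZ);
\end{gathered}
\end{equation}
see \cite[\S2]{Ka}.

\subsection{Varieties of lines and Markman's bundles}\label{subsec:HK}
Let \(F\) be the variety of lines on a cubic fourfold \(X\), with Pl\"ucker
class \(g\), and let
\[
 X\xleftarrow{\ p\ }P\xrightarrow{\ q\ }F
\]
be the universal line. Beauville and Donagi \cite{BD} proved that \(F\) is a
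hyperk\"ahler fourfold of \(\mathrm{K3}^{[2]}\) type. For the
Beauville--Bogomolov form, \(g\) has square \(6\) and divisibility \(2\).
The map \(y\mapsto\hat y=q_*p^*y\) is an isomorphism of Hodge structures
from \(L(X)\) onto \(g^\perp\subset H^2(F,\ZZ)\), up to Tate twist. It
changes the sign of the form, and
\begin{equation}\label{eq:BD}
 \int_F\hat y\,\hat z\,g^2=-6\,(y,z).
\end{equation}
Moreover, \(H^4(F,\QQ)=\operatorname{Sym}^2H^2(F,\QQ)\).

Let \(\Lambda\) be the \(\mathrm{K3}^{[2]}\) lattice. Its discriminant group
has order two. We recall two consequences of the global Torelli theorem and
the surjectivity of the period map; see \cite[\S\S5 and~9]{Ma1}.
\begin{enumerate}
\item[(H1)] Projective manifolds of \(\mathrm{K3}^{[2]}\) type with Hodge
isometric integral second cohomology are birational. They are then derived
equivalent \cite{MSYZ}.
\item[(H2)] Let \(\omega\) be a period, and let \(k\in\Lambda\otimes\RR\)
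have type \((1,1)\) and positive square. Suppose that \(k\) is not
orthogonal to any nonzero rational \((1,1)\)-class. Then some marked
manifold has period \(\omega\) and has \(k\) as a K\"ahler class.
\end{enumerate}

For a perfect complex \(E\) of nonzero rank, put
\[
 \kappa(E)=\ch(E)\exp\bigl(-c_1(E)/\rk E\bigr).
\]
This class is also defined for twisted complexes, and it is multiplicative.
The Mukai pairing on a hyperk\"ahler manifold is the pairing on cohomology
that corresponds to the Euler pairing under \(\ch(-)\sqrt{\td}\). The
following is the construction in \cite{Ma2} for isometries of \(r\)-cyclic
type, stated in dimension four.

\begin{theorem}[Markman]\label{thm:Markman}
Let \(Y,Y'\) be projective manifolds of \(\mathrm{K3}^{[2]}\) type. Let
\(f:H^2(Y,\QQ)\to H^2(Y',\QQ)\) be a Hodge isometry that sends some K\"ahler
class to a K\"ahler class. Suppose that \(f=f_0\circ\rho_u\), where \(f_0\)
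is an integral isometry and \(u\in H^2(Y,\ZZ)\) has divisibility one and
square \(2r\geq4\). Then there is a twisted vector bundle \(E\) of rank
\(2r^2\) on \(Y\times Y'\) with the following properties.
\begin{enumerate}
\item[(i)] The correspondence \(\kappa(E)\sqrt{\td(Y\times Y')}\) is an
isometry for the Mukai pairings.
\item[(ii)] The triple \((Y,Y',\PP(E))\) deforms to
\((S^{[2]},M^{[2]},\PP(\mathcal U^{[2]}))\). Here \(S,M\) are K3 surfaces,
\(\mathcal U\) is a universal bundle of rank \(r\) on \(S\times M\), and
\(\mathcal U^{[2]}\) is obtained from \(\mathcal U\boxtimes\mathcal U\) by
the Bridgeland--King--Reid equivalences.
\end{enumerate}
\end{theorem}

\section{Decomposition of the diagonal}

\subsection{Correspondences with surfaces}
The next proposition is the argument of \cite[proof of Theorem~3.1]{V2},
carried out in Chow groups as in \cite{Sh}. We include the proof.

\begin{proposition}\label{prop:surface}
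Let \(X\) be a smooth projective fourfold with a decomposition of the
diagonal. There are a surface \(Z\) and cycles \(\alpha\in\CH^3(X\times Z)\)
and \(\beta\in\CH^3(Z\times X)\) such that
\[
 \Delta_X=\beta\circ\alpha+X\times x+x\times X .
\]
\end{proposition}
\begin{proof}
The correspondence \(\Gamma=\Delta_X-X\times x-x\times X\) is a symmetric
idempotent. It vanishes on \(X^\circ\times X\) for a dense open subset
\(X^\circ\). Choose a birational morphism \(\sigma:\widetilde X\to X\) from
a smooth projective variety, which is an isomorphism over \(X^\circ\), such
that the complement of \(X^\circ\) is a simple normal crossing divisor. Let
\(j_i:D_i\hookrightarrow\widetilde X\) be its components. Localization and
transposition give
\[
 \Gamma\circ\sigma_*=\sum_i\gamma_i\circ j_i^*,\qquad
 \sigma^*\circ\Gamma=\sum_k j_{k*}\circ\gamma_k^t,
\]
with \(\gamma_i\in\CH^3(D_i\times X)\). Since \(\sigma_*\sigma^*\) is the
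identity,
\[
 \Gamma=\Gamma\circ\Gamma=\sum_{i,k}\gamma_i\circ j_i^*j_{k*}\circ\gamma_k^t.
\]
For \(i\ne k\), the correspondence \(j_i^*j_{k*}\) is restriction to the
surface \(D_i\cap D_k\) followed by pushforward. For \(i=k\), it is
multiplication by the first Chern class of the normal bundle, which is a
difference of smooth surfaces in \(D_i\). Take for \(Z\) the disjoint union
of all these surfaces. The restrictions of the \(\gamma_k^t\) and of the
\(\pm\gamma_i\) define \(\alpha\) and \(\beta\).
\end{proof}

\begin{lemma}\label{lem:products}
Let \(X\) be a smooth projective fourfold satisfying \eqref{eq:hyp}, and let
\(Z\) be a surface. Every class in \(\CH^i(X\times Z)\) with \(i\leq2\) is
decomposable. Consequently, every class in \(K(X\times Z)\) is the sum of a
decomposable class and an element of \(F^3K(X\times Z)\).
\end{lemma}
\begin{proof}
We may assume that \(Z\) is connected. The case \(i=0\) is clear. Since
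\(H^1(X,\OO_X)=0\), divisor classes on \(X\times V\) are decomposable for
every smooth projective \(V\).

Let \(\gamma\in\CH^2(X\times Z)\). After subtracting classes pulled back
from the factors, we may assume that \(\gamma\) restricts to zero on
\(X\times z\) and on \(x\times Z\), for some points \(z\) and \(x\). Let
\(\Omega\) be an algebraic closure of \(\CC(Z)\). The restriction of
\(\gamma\) to the geometric generic fiber \(X_\Omega\) is algebraically
equivalent to \(\gamma|_{X\times z}=0\). The field \(\Omega\) is abstractly
isomorphic to \(\CC\), and \(X_\Omega\) again satisfies \eqref{eq:hyp}. By
\eqref{eq:BS}, this restriction vanishes. Hence, for some \(N>0\), the class
\(N\gamma\) is supported on \(X\times C\) for a curve \(C\subset Z\). It is
then the pushforward of a divisor class on the product of \(X\) with the
normalization of \(C\), so it is decomposable. Since it restricts to zero on
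\(x\times Z\), we obtain
\[
 N\gamma=\sum_i D_i\times M_i,\qquad M_i\in\Pic(Z),
\]
where \((D_i)\) is a basis of \(\Pic(X)=H^2(X,\ZZ)\).

By the K\"unneth formula, \([\gamma]=\sum D_i\otimes y_i\) with
\(y_i\in H^2(Z,\ZZ)\) and \(Ny_i=c_1(M_i)\). The \(y_i\) are algebraic by
the Lefschetz \((1,1)\)-theorem. After subtracting an element of
\(\Pic(X)\otimes\Pic(Z)\) from \(\gamma\), we may assume that all \(y_i\)
vanish. Then \(M_i\in\Pic^0(Z)\). This group is divisible, so a further
subtraction gives \(N\gamma=0\). Now
\[
 \lambda(\gamma)\in H^3(X\times Z,\QQ/\ZZ)
 =H^3(Z,\QQ/\ZZ)\oplus\bigl(\Pic(X)\otimes H^1(Z,\QQ/\ZZ)\bigr).
\]
The first component vanishes because \(\gamma|_{x\times Z}=0\). The second
is the image under \(\lambda\) of an element of
\(\Pic(X)\otimes\Pic(Z)_{\mathrm{tors}}\). Since \(\lambda\) is injective,
\(\gamma\) is decomposable.

The last assertion follows by subtracting decomposable classes successively
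in \(\gr^0_F\), \(\gr^1_F\), and \(\gr^2_F\).
\end{proof}

\subsection{From \texorpdfstring{\(K\)}{K}-theory to Chow groups}
Throughout this subsection, \(X\) is a smooth projective fourfold satisfying
\eqref{eq:hyp}.

\begin{proposition}\label{prop:injective}
The map \(\varphi:\CH^4(X\times X)\to\gr^4_FK(X\times X)\) is injective.
\end{proposition}
\begin{proof}
Put \(W=X\times X\). Then \(\CH_0(W)=\ZZ\), and the odd cohomology of \(W\)
with finite coefficients vanishes. Let \(\mathcal K_i\) denote the Zariski
sheaf of Quillen \(K\)-groups. We first show that
\[
 B_i=H^{i-1}(W,\mathcal K_i)\simeq H^{2i-1}(W,\ZZ(i))
\]
is divisible for \(i=1,2,3\). We have \(B_1=\CC^\times\). For every \(n>0\),
the Kummer sequence gives
\[
 H^{2i-1}_\et(W,\ZZ(i))/n\hookrightarrow H^{2i-1}(W,\ZZ/n)=0 .
\]
Thus \(H^{2i-1}_\et(W,\ZZ(i))\) is divisible. By \eqref{eq:BL}, so is
\(B_2\). The group \(H^4_{\mathrm{nr}}(W,\QQ/\ZZ)\) has finite exponent, so
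the last map in \eqref{eq:BL} is zero. Hence \(B_3=H^5_\et(W,\ZZ(3))\) is
divisible as well.

Consider the Brown--Gersten--Quillen spectral sequence \cite[\S7]{Qu}
\[
 E_2^{a,-b}=H^a(W,\mathcal K_b)\Longrightarrow K_{b-a}(W).
\]
The surjection \(E_2^{a,-a}\to E_\infty^{a,-a}\) is \(\varphi\). Its kernel
has finite exponent. Therefore every differential with target
\(E_r^{a,-a}\) has image of finite exponent, and vanishes if its source is
divisible. Fix \(i\leq3\). By induction on \(r\), the group \(E_r^{i-1,-i}\)
is a quotient of \(B_i\), and the differential leaving it is zero. Every
differential with target \(E_r^{4,-4}\) and nonzero source is of this form.
Hence \(E_2^{4,-4}=E_\infty^{4,-4}\).
\end{proof}

\begin{lemma}\label{lem:strict}
A decomposable class \(\delta\in F^4K(X\times X)\) lifts a decomposable
cycle of codimension four.
\end{lemma}
\begin{proof}
By \eqref{eq:BS}, the groups \(\gr_F^cK(X)=\CH^c(X)\) with \(c\leq2\) are
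free of finite rank and inject into rational cohomology. Choose elements
\(e_i\in F^{c_i}K(X)\) lifting bases of these groups, with \(e_0=1\). Then
\(K(X)=\bigoplus\ZZ e_i\oplus F^3K(X)\). Modulo the subgroup
\(\sum_{a+b\geq4}F^aK(X)\boxtimes F^bK(X)\), we may therefore assume that
\[
 \delta=\sum_{c_i+c_j\leq3}n_{ij}\,e_i\boxtimes e_j+1\boxtimes d+d'\boxtimes1,
 \qquad d,d'\in F^3K(X).
\]
If some \(n_{ij}\) is nonzero, choose one with \(c_i+c_j\) minimal. The
component of \(\ch(\delta)\) in \(H^{2c_i}(X,\QQ)\otimes H^{2c_j}(X,\QQ)\)
is then nonzero. This contradicts \(\delta\in F^4\). Thus all \(n_{ij}\)
vanish. Restriction to \(x\times X\) and to \(X\times x\) now shows that
\(d\) and \(d'\) lie in \(F^4K(X)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose that \(X\) has a decomposition of the diagonal. Let \(a,b\) lift the
cycles \(\alpha,\beta\) of Proposition~\ref{prop:surface}. Then
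\[
 b\circ a+[\OO_{X\times x}]+[\OO_{x\times X}]=[\OO_\Delta]+\nu,
 \qquad \nu\in F^5K(X\times X).
\]
The \(k\)-fold composite of \(\nu\) lies in \(F^{4+k}\), so \(\nu\) is
nilpotent. Hence the right side is an automorphism of \(U(X)\). The left
side factors through \(U(Z)\oplus U(\mathrm{pt})^{\oplus2}\). Thus \(U(X)\)
is a direct summand of \(U(Z\sqcup\PP^2)\).

Conversely, suppose that \([\OO_\Delta]=b\circ a\), with
\(a\in K(X\times Z)\) and \(b\in K(Z\times X)\). By
Lemma~\ref{lem:products}, the classes \(a,b\) differ by decomposable classes
from elements \(a',b'\in F^3\). Let \(a',b'\) lift cycles \(\alpha,\beta\)
of codimension three. Then \(b'\circ a'\) lies in \(F^4\) and lifts
\(\beta\circ\alpha\). The class \([\OO_\Delta]-b'\circ a'\) is decomposable
and lies in \(F^4\). Lemma~\ref{lem:strict} and
Proposition~\ref{prop:injective} give
\[
 \Delta_X=\beta\circ\alpha+\delta\quad\text{in }\CH^4(X\times X),
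\]
with \(\delta\) decomposable. Restrict this equality to the generic point of
the first factor. The cycle \(\alpha\) restricts to an element of
\(\CH^3(Z_{\CC(X)})=0\), so \(\beta\circ\alpha\) restricts to zero. The
cycle \(\delta\) restricts to a zero-cycle defined over \(\CC\), necessarily
of degree one. The localization sequence now gives \eqref{eq:dec}.
\end{proof}

\subsection{Odd isogenies of varieties of lines}
For projective manifolds \(Y,Y'\) of \(\mathrm{K3}^{[2]}\) type, write
\(Y\rightsquigarrow Y'\) if there is a class \(G\in K(Y\times Y')\) such
that
\[
 G_H:\KK(Y)\longrightarrow\KK(Y')
\]
is an isomorphism. This relation is transitive, and it holds for derived
equivalent manifolds.

\begin{lemma}\label{lem:untwist}
In the situation of Theorem~\ref{thm:Markman}, suppose that \(r\) is odd.
Suppose also that each of \(Y,Y'\) has an integral \((1,1)\)-class of
divisibility two that is primitive. Then \(Y\rightsquigarrow Y'\).
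\end{lemma}
\begin{proof}
We first show that the Brauer class of \(E\) has odd order. It is the image
of a topological invariant
\[
 \theta=\theta_Y+\theta_{Y'}\in H^2(Y\times Y',\QQ/\ZZ)
 =H^2(Y,\QQ/\ZZ)\oplus H^2(Y',\QQ/\ZZ)
\]
of \(\PP(E)\), which for an untwisted bundle is \(c_1/\rk\). We compute it
at the special fiber in Theorem~\ref{thm:Markman}(ii). Let
\(\varpi:\operatorname{Bl}_\Delta(S\times S)\to S^{[2]}\) be the quotient
map, and let \(2\delta\) be the class of its branch divisor. Over a reduced
point \(\{m_1,m_2\}\in M^{[2]}\), the bundle \(\mathcal U^{[2]}\) restricts,
up to a line bundle, to the pushforward by \(\varpi\) of the pullback of
\(\mathcal U_{m_1}\boxtimes\mathcal U_{m_2}\). This pushforward has rank
\(2r^2\) and first Chern class \(2r\,c_1(\mathcal U_{m_1})-r^2\delta\).
Hence
\[
 \theta_{S^{[2]}}=\frac{c_1(\mathcal U_{m_1})}{r}-\frac\delta2 .
\]
Since \(r\) is odd, its two-primary part is \(\delta/2\), the nonzero
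element of the discriminant group. This description is invariant under
deformation. By hypothesis, the nonzero element of the discriminant group of
\(H^2(Y,\ZZ)\) is represented by a rational \((1,1)\)-class. It therefore
maps to zero in the Brauer group. Thus the Brauer class \(\alpha_Y\) defined
by \(\theta_Y\) has odd order. The same argument applies to \(\alpha_{Y'}\).

A Brauer class of odd order over a field has odd index. By extension from
the generic point, we obtain an \(\alpha_Y^{-1}\)-twisted coherent sheaf
\(V\) of odd rank on \(Y\). Choose \(V'\) on \(Y'\) in the same way. The
derived tensor product \(E\otimes(V\boxtimes V')\) is an untwisted perfect
complex. Let \(G\) be its class. The multiplicativity of \(\kappa\) gives
\[
 \ch(G)=\kappa(E)\cdot(\mu\boxtimes\mu'),
\]
where \(\mu\in H^*(Y,\QQ)\) and \(\mu'\in H^*(Y',\QQ)\) have degree-zero
components \(\rk V\) and \(\rk V'\).

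On Mukai vectors, \(G\) therefore acts as multiplication by \(\mu\),
followed by the isometry of Theorem~\ref{thm:Markman}(i), followed by
multiplication by \(\mu'\). The lattices of Mukai vectors of topological
\(K\)-theory classes on \(Y\) and \(Y'\) have the same nonzero discriminant.
In bases of these lattices, the isometry has determinant \(\pm1\). The two
multiplications are triangular, and their determinants are powers of
\(\rk V\) and \(\rk V'\). Thus \(G\) induces a homomorphism of odd
determinant between these lattices. It becomes an isomorphism over \(\Zt\).
\end{proof}

\begin{proposition}\label{prop:lines}
Let \(X,X'\) be smooth cubic fourfolds, with varieties of lines \(F,F'\). If
there is a Hodge isometry \(\psi:L(X)_{(2)}\to L(X')_{(2)}\), then
\(F\rightsquigarrow F'\).
\end{proposition}
\begin{proof}
Choose markings of \(F\) and \(F'\) that send both Pl\"ucker classes to the
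same vector \(g_0\in\Lambda\). Then \(\psi\) becomes an isometry of
\((g_0^\perp)_{(2)}\). By (L2),
\[
 \psi=\rho_{u_k}\cdots\rho_{u_1},
\]
where each \(u_i\in g_0^\perp\) is primitive and \((u_i,u_i)/2\) is odd. Let
\(\omega_0\) be the period of \(F\), and put
\(\omega_i=\rho_{u_i}(\omega_{i-1})\). Then \(\omega_k\) is the period of
\(F'\). Every \(\omega_i\) is orthogonal to \(g_0\). Hence every manifold
with period \(\omega_i\) is projective and has a primitive \((1,1)\)-class
of divisibility two. By (H1), any two such manifolds are derived equivalent.
It therefore suffices to find, for each \(i\), manifolds
\(Y\rightsquigarrow Y'\) with periods \(\omega_{i-1}\) and \(\omega_i\).

Write \(u=u_i\) and \((u,u)=\pm2r\) with \(r>0\). If \(r=1\), then
\(\rho_u\) is integral, and we take \(Y=Y'\) with two markings. Suppose that
\(r>1\). A primitive vector of \(\Lambda\) has divisibility one or two.
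Since \((g_0^\perp)_{(2)}\) is unimodular, \(u\) has divisibility one. By
Eichler's criterion, \(u=e\pm rf\) for a standard basis \(e,f\) of a
hyperbolic plane in \(\Lambda\). The reflections \(\rho_{e+rf}\) and
\(\rho_{e-rf}\) differ by the integral isometry that acts as \(-1\) on this
plane and as \(1\) on its complement. Thus \(\rho_u\) has the form required
in Theorem~\ref{thm:Markman}.

Choose a class \(k\) as in (H2) for the period \(\omega_{i-1}\). Since
\(\rho_u\) is rational, \(\rho_u(k)\) satisfies the same conditions for
\(\omega_i\). We obtain marked manifolds \(Y,Y'\) with these periods, on
which \(k\) and \(\rho_u(k)\) are K\"ahler. Lemma~\ref{lem:untwist} applies.
\end{proof}

\subsection{Odd isogenies of cubic fourfolds}
Keep the notation of \S\ref{subsec:HK}, and put
\(\xi=1-[\OO_F(-g)]\in K(F)\). For \(i=0,1\), consider the
\(K\)-theoretic correspondences
\[
 a_i=\xi^i\cdot q_*p^*(-)\in K(X\times F),\qquad
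 b_i=p_*q^*(\xi^i\cdot-)\in K(F\times X).
\]
With \(\pi\) as in \eqref{eq:proj}, they define Hodge maps
\[
 A_i=(a_i)_H:L(X)_{(2)}\to\KK(F),\qquad
 B_i=\pi\circ(b_i)_H:\KK(F)\to L(X)_{(2)} .
\]

\begin{lemma}\label{lem:nine}
We have \(B_0A_1=B_1A_0=9\) and \(B_1A_1=-6\).
\end{lemma}
\begin{proof}
Let \(y,z\in L(X)\). The relative tangent bundle \(T_q\) has first Chern
class \(2p^*h-q^*g\). Since \(hy=0\),
\[
 q_*(p^*y\cdot\td T_q)=\hat y\,\tau,\qquad
 \tau=\frac g{e^g-1}=1-\frac g2+\cdots .
\]
By Riemann--Roch for \(q\), we get \(A_iy=\ch(\xi)^i\,\hat y\,\tau\). We
also have \(z\cdot\td X=z\). Riemann--Roch for \(p\) therefore gives, for
\(w\in\KK(F)\),
\[
 (B_jw,z)=\int_Pq^*\bigl(\ch(\xi)^jw\bigr)\,\td P\cdot p^*z
 =\int_F\ch(\xi)^j\,w\,\hat z\,\tau\,\td F .
\]
Hence
\[
 (B_jA_iy,z)=\int_F\hat y\,\hat z\,(1-e^{-g})^{i+j}\,\tau^2\,\td F .
\]
Since \(c_1(F)=0\), the component of \((1-e^{-g})^{i+j}\tau^2\td F\) in
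\(H^4(F,\QQ)\) is \(-\tfrac32g^2\) when \(i+j=1\), and \(g^2\) when
\(i+j=2\). The result follows from \eqref{eq:BD}.
\end{proof}

Using the intersection form, we regard a map
\(L(X)_\QQ\to L(X')_\QQ\) as a class in \(H^8(X\times X',\QQ)\).

\begin{proposition}\label{prop:odd}
Let \(X,X'\) be smooth cubic fourfolds, with hyperplane classes \(h,h'\),
and let \(\psi:L(X)_{(2)}\to L(X')_{(2)}\) be a Hodge isometry. There are a
class \(c\in K(X\times X')\) and a unit \(m\in\Zt^\times\) such that
\begin{equation}\label{eq:odd}
 \ch(c)\in m\psi+\QQ[h,h'].
\end{equation}
\end{proposition}
\begin{proof}
Put \(L=L(X)_{(2)}\). Assume first that the Hodge group of \(L_\QQ\) is
\(\SO(L_\QQ)\). Then the Hodge endomorphisms of \(L\) are the scalars in
\(\Zt\). Up to Tate twist, the irreducible Hodge structure \(L_\QQ\) occurs
once in each of \(H^2(F,\QQ)\), \(H^4(F,\QQ)\), and \(H^6(F,\QQ)\). The same
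is true for \(F'\). Let \(M\) and \(M'\) be the modules of Hodge maps from
\(L\) to \(\KK(F)\) and to \(\KK(F')\), respectively. Both are free of rank
three over \(\Zt\). By Proposition~\ref{prop:lines}, there is a class
\(G\in K(F\times F')\) such that composition with \(G_H\) is an isomorphism
\(M\to M'\).

By Lemma~\ref{lem:nine}, the matrix of scalars
\[
 (B_jA_i)=\begin{pmatrix}*&9\\9&-6\end{pmatrix}
\]
is invertible over \(\Zt\). Hence \(A_0,A_1\) are linearly independent in
\(M/2M\), and \(G_HA_0,G_HA_1\) span a plane in \(M'/2M'\). Use primes for
the correspondences attached to \(X'\). The two linear forms
\[
 M'\longrightarrow\Zt,\qquad A\longmapsto\psi^{-1}B'_jA,
\]
are also independent modulo two. This follows by evaluating them on
\(A'_0\psi\) and \(A'_1\psi\), and applying Lemma~\ref{lem:nine} to \(X'\).
Their common kernel in the three-dimensional space \(M'/2M'\) is a line, so
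it does not contain that plane. Thus, for some \(i\) and \(j\),
\[
 m=\psi^{-1}B'_jG_HA_i\in\Zt^\times .
\]
Put \(c=b'_j\circ G\circ a_i\). Under our assumption, the rational Hodge
classes on \(X\times X'\) are spanned by \(\psi\) and the monomials in
\(h,h'\). Since \(c_H\) acts on \(L\) as \(m\psi\), we obtain
\eqref{eq:odd}.

Now let \(X\) be arbitrary. The isometry \(\psi\) identifies the period
domains of \(L(X)\) and \(L(X')\). By the local Torelli theorem, there are
families of cubic fourfolds \(X_t\) and \(X'_t\) over a small ball
\(\mathcal B\) in this domain, with central fibers \(X\) and \(X'\), such
that \(\psi\) is a Hodge isometry for every \(t\in\mathcal B\). The relative
Hilbert scheme of the family \(X_t\times X'_t\) has countably many connected
components, and each is proper over \(\mathcal B\). Choose \(t\) outside the
images of those components that do not surject onto \(\mathcal B\), and such
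that the Hodge group at \(t\) is \(\SO(L_\QQ)\). This excludes only
countably many proper analytic subsets.

The class \(c_t\) constructed above is an integral combination of structure
sheaves of subvarieties of \(X_t\times X'_t\). Each of these subvarieties
lies in a connected flat family that has a member in \(X\times X'\). The
Chern character is locally constant in a flat family. The same combination
of these members therefore satisfies \eqref{eq:odd}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A smooth cubic fourfold satisfies \eqref{eq:hyp}. Part (b) follows from
Theorem~\ref{thm:general} and \eqref{eq:Ku}.

For (a), it suffices by symmetry to assume that \(X\) has a decomposition of
the diagonal and to construct one on \(X'\). The lattices \(L(X)\) and
\(L(X')\) are abstractly isometric. By (L1), the odd isogeny extends to an
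isometry \(\psi:L(X)_{(2)}\to L(X')_{(2)}\). It is a Hodge isometry, since
the complements of the transcendental lattices have type \((2,2)\). Let
\(c\) and \(m\) be as in Proposition~\ref{prop:odd}. Then \(c_H\) acts on
\(T(X)_\QQ\) as \(m\psi\), and the transpose \(c^t\) acts on \(T(X')_\QQ\)
as \(m\psi^{-1}\).

Let \(Z,\alpha,\beta\) be as in Proposition~\ref{prop:surface}, and let
\(a,b\) lift \(\alpha,\beta\). By Lemma~\ref{lem:products}, the classes
\[
 a\circ c^t\in K(X'\times Z),\qquad c\circ b\in K(Z\times X')
\]
differ by decomposable classes from lifts \(a',b'\) of integral cycles
\(\alpha',\beta'\) of codimension three.

Let \(T(Z)_\QQ\subset H^2(Z,\QQ)\) be the orthogonal complement of
\(\NS(Z)\). Decomposable classes act as zero on \(T(X')_\QQ\) and on
\(T(Z)_\QQ\). Moreover, on the transcendental subspaces, each of
\(a,b,a',b'\) acts as the cycle that it lifts. Indeed, all further terms in
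its action take values in \(H^4(Z)\), or in the cohomology of a cubic in
degrees six and eight. These groups consist of Hodge classes, so they
receive no nonzero Hodge map from a transcendental subspace. Since
\(\beta_*\alpha_*\) is the identity on \(H^4(X)\), we conclude that
\[
 \beta'_*\alpha'_*=(m\psi)\,\beta_*\alpha_*\,(m\psi^{-1})=m^2
 \quad\text{on }T(X')_\QQ .
\]
The integral correspondence \(\Gamma=\beta'\circ\alpha'\) preserves the
nonzero lattice \(T(X')\). Hence \(m^2\) is an odd integer.

Consider the integral Hodge class \(m^2[\Delta_{X'}]-[\Gamma]\). Its
K\"unneth component in \(H^4\otimes H^4\) annihilates \(T(X')\), so it lies
in \(A(X')\otimes H^4(X',\ZZ)\). Being a Hodge class, it lies in
\(A(X')\otimes A(X')\). By (C1), this component and all the others are
classes of decomposable cycles. Thus
\[
 m^2[\Delta_{X'}]=[\Gamma]+[\delta]\quad\text{in }H^8(X'\times X',\ZZ),
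\]
with \(\delta\) decomposable. As in the proof of Theorem~\ref{thm:general},
the cycle \(\Gamma\) vanishes at the generic point of the first factor. The
only external products that dominate the first factor are multiples of
\(X'\times x'\), for a point \(x'\in X'\). It follows that
\(m^2[\Delta_{X'}-X'\times x']\) is the class of a cycle supported on
\(D\times X'\), with \(D\ne X'\). By (C2), the same holds with \(2\) in
place of \(m^2\). Since \(m^2\) is odd, \eqref{eq:dec} holds in integral
cohomology. By (C3), \(X'\) has a decomposition of the diagonal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) Gushel--Mukai and Verra fourfolds are Fano and satisfy \eqref{eq:hyp};
see \cite{DK} and \cite{GvG}. The K3 category of a Gushel--Mukai fourfold is
its Kuznetsov component \cite{KP}. That of a Verra fourfold is the Clifford
component of one of its quadric surface bundles \cite{Kuz2}. In each case,
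its complement is generated by an exceptional collection. Hence \(U(X)\) is
a summand of the \(K\)-motive of a surface if and only if the \(K\)-motive
of the K3 category is. Theorem~\ref{thm:general} applies.

(2) Let \(L\) be the abstract primitive lattice of a cubic fourfold. The
transcendental lattice of a very general member of \(\cC_d\) is
\(T_d=w_d^\perp\), where \(w_d\in L\) is primitive. Its square is \(3d\) if
\(d\equiv2\pmod6\), and \(d/3\) if \(d\equiv0\pmod6\) \cite[\S3.2]{Has}. The
ratio of the squares of \(w_{dm^2}\) and \(w_d\) is therefore the square of
a unit of \(\Zt\). By (L1), there is an isometry
\((T_d)_{(2)}\simeq(T_{dm^2})_{(2)}\). It identifies the two period domains,
and it matches their very general points. These points are periods of smooth
cubic fourfolds \cite{La,Lo}. Corresponding cubics are related by an odd
isogeny, and Theorem~\ref{thm:main}(a) applies.

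(3) Put \(T=T(X)\), and let \(\omega\) be the period of \(X\). For a
skew-adjoint endomorphism \(N\) of \(T_{(2)}\), the Cayley transform
\((1+2N)(1-2N)^{-1}\) is an isometry of \(T_{(2)}\). Since \(\Zt\) is dense
in \(\RR\), these isometries \(\gamma\) are dense in \(\SO(T\otimes\RR)\).
Hence the points \(\gamma(\omega)\) are dense in the component of the period
domain of \(T\) that contains \(\omega\). By the local Torelli theorem, the
cubics with such periods are dense among the deformations in question. Each
has transcendental lattice \(T\), because \(\gamma\) is rational, and
\(\gamma\) is an odd isogeny from \(X\) to it. We conclude by
Theorem~\ref{thm:main}(a).
\end{proof}

\begin{remark}
Rationality is not preserved by odd isogenies. The members of \(\cC_{14}\)
are rational. By the proof of Corollary~\ref{cor:main}(2), a very general
member of \(\cC_{126}\) is related to one of them by an odd isogeny. It has
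no associated K3 surface, since \(9\mid126\), and so it is irrational by
\cite{Gu}.
\end{remark}

\begin{remark}
Suppose that \(X\) contains a plane with smooth discriminant sextic. Let
\(B\) be the associated K3 double plane and \(\alpha_X\) the Clifford class.
Then \(\Ku(X)\simeq D^b(B,\alpha_X)\) by \cite{Kuz}. By \cite{Si}, the
rationality of \(X\) is determined by the lattice \(A(X)\). By
Theorem~\ref{thm:main}(b), the question of the universal triviality of
\(\CH_0(X)\), considered in \cite{ACP}, is equivalent to the following
question about the twisted K3 surface alone: is \(U(D^b(B,\alpha_X))\) a
direct summand of the \(K\)-motive of an untwisted surface?
\end{remark}

\end{document}
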